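\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=2.5cm]{geometry}
\usepackage[colorlinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\tf}{\mathfrak{t}}
\newcommand{\Ac}{\mathcal{A}}
\newcommand{\Cc}{\mathcal{C}}
\newcommand{\Dc}{\mathcal{D}}
\newcommand{\Mc}{\mathcal{M}}
\newcommand{\Uc}{\mathcal{U}}
\newcommand{\Vc}{\mathcal{V}}
\newcommand{\Xc}{\mathcal{X}}
\newcommand{\Yc}{\mathcal{Y}}
\newcommand{\bS}{\boldsymbol{\Sigma}}
\newcommand{\Br}{\operatorname{Br}}
\newcommand{\Rib}{\operatorname{Rib}}
\newcommand{\Mod}{\operatorname{Mod}}
\newcommand{\Hom}{\operatorname{Hom}}
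\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Sto}{\operatorname{Sto}}
\newcommand{\re}{\operatorname{Re}}

\begin{document}

\title[Faithfulness of wild mapping class group actions]{On the faithfulness of wild mapping class group actions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
To describe the monodromy of isomonodromic deformations of irregular connections, Boalch attached to each Riemann surface with irregular types a wild character variety, on which a wild mapping class group acts.
This group is assembled from an ordinary mapping class group and from braid groups of root arrangements.
The kernel of the action of the former is known from Teichm\"uller theory, but this argument says nothing about the latter.
In this article we prove that the whole group acts faithfully, for every complex simple structure group and all untwisted irregular types, not all zero. The only excluded surface is the sphere with one marked point, where the statement is false.
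We deduce that Lusztig's action of the braid group on $U_q(\mathfrak g)$ is faithful in every finite type.
The proof identifies certain tropical Stokes data with multiplicities of spherical objects in a $2$-Calabi--Yau category.
\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

A mapping class of a surface is determined, up to a few hyperelliptic involutions, by its action on the character variety of any complex simple group. The reason is that this variety contains a copy of Teichm\"uller space. In terms of differential equations, the nonlinear monodromy of the isomonodromy equations with regular singularities remembers the loop that produced it.

Connections with irregular singularities have further deformation parameters, namely their irregular types. In \cite{Bo02,Bo14}, Boalch showed that loops in the enlarged parameter space act by algebraic Poisson automorphisms on spaces of Stokes data. The groups that appear contain the pure braid groups of all finite root systems. In general these braids do not come from diffeomorphisms of the surface, and they leave the underlying local system unchanged, so Teichm\"uller space does not detect them.

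In this article, we show that the Stokes data do detect them.

\subsection{Previous results}

\subsubsection{Wild character varieties and their symmetries}
Fix a complex simple group $G$. A \emph{wild Riemann surface} $\bS$ is a compact Riemann surface with marked points, each of which carries an irregular type. Boalch \cite{Bo14} constructed the \emph{wild character variety} $\Mc_B(\bS)$, and proved that these varieties form a local system over the base of any admissible deformation of $\bS$. Hence the fundamental group $\Gamma_{\bS}$ of the moduli stack of such deformations, called the (pure) \emph{wild mapping class group}, acts on $\Mc_B(\bS)$. The structure of $\Gamma_{\bS}$ was studied by Dou\c{c}ot, Rembado and Tamiozzo \cite{DRT1,DRT2}. They decomposed its local part into fundamental groups of hyperplane complements and, in type $A$, described it by cabling of braids.

\subsubsection{The quantum Weyl group}
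The basic example is a connection with a pole of order two and regular semisimple leading term. Up to a covering, its Stokes data form the dual Poisson--Lie group $G^*$. De Concini, Kac and Procesi \cite{DKP} obtained an action of the braid group on $G^*$ as the classical limit of Lusztig's action on $U_q(\mathfrak g)$ \cite{Lu93}, and Boalch \cite{Bo02} identified it with the action coming from isomonodromy. Braid group actions on more general moduli spaces of local systems with flags were constructed by Goncharov and Shen \cite{GS}.

\subsubsection{Known cases of faithfulness}
In type $A$, the Fourier--Laplace transform relates the basic example to tame character varieties of a punctured sphere. For $\operatorname{SL}_3$ one finds the dynamics of Painlev\'e VI, whose faithfulness is well known, see \cite{CL}. For the sphere with one marked point, Fraser \cite{Fr} and Casals and Gao \cite{CG} determined the groups that act in some cases attached to small Grassmannians. In all finite types, Kashiwara, Kim, Oh and Park \cite{KKOP} proved that the braid group acts faithfully on the bosonic extension of a quantum group. That algebra has infinitely many generators, and it corresponds to infinite sequences of flags, whereas Stokes data are \emph{periodic} sequences. To the best of our knowledge, faithfulness was open for general $G$, already in the basic example.

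\subsubsection{Piecewise-linear and categorical actions} \label{sss:credit}
Our method builds on several known ideas. Dynnikov \cite{Dy} detected ordinary braids by a piecewise-linear action on integer vectors. The piecewise-linear maps that we use are Lusztig's \cite{Lu93,Lu94}, and their action on non-periodic data appears in Park's work on extended crystals \cite{Pk}. Baumann, Kamnitzer and Tingley \cite{BKT} interpreted Lusztig's data as Harder--Narasimhan multiplicities of modules over a preprojective algebra. Bapat, Deopurkar and Licata \cite{BDL} used such multiplicities of spherical objects to study braid groups. Finally, we rely on the faithfulness of the action by spherical twists, due to Khovanov, Seidel and Thomas \cite{KS,ST} in type $A$, and to Brav and Thomas \cite{BT} in types $ADE$.

\subsection{Main results}

\subsubsection{Faithfulness of the action}
Our main result is Theorem \ref{thm:main}. Let $\bS$ be a wild Riemann surface of any genus, with arbitrary untwisted irregular types, at least one of which is nonzero. If $\bS$ is not a sphere with a single marked point, then
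\[
\Gamma_{\bS}\longrightarrow \operatorname{Aut}\big(\Mc_B(\bS)\big)
\]
is injective. The leading coefficients of the irregular types need not be regular, and the pole orders are arbitrary. As a consequence, we obtain in Corollary \ref{cor:Lusztig} that Lusztig's automorphisms $T_i$ of $U_q(\mathfrak g)$ satisfy no relation besides the consequences of the braid relations.

For the sphere with one marked point the action can have a large kernel, which we do not determine, see Remark \ref{rem:sphere}.

\subsubsection{The local statement: periodic galleries}
The heart of the proof is Theorem \ref{thm:galleries}. To a positive braid $\beta$ one attaches a variety $\Xc(\beta)$ of sequences of flags that are periodic up to an element of $G$. When $\beta$ is divisible by the full twist, its centralizer acts on $\Xc(\beta)$, and we prove that only the powers of $\beta$ preserve the general $G$-orbit. The theorem also includes a parabolic version, which is needed when the irregular type has a nonabelian centralizer.

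The difficulty is that the period is fixed while the acting braid is arbitrarily long, so that contributions from different periods might cancel. We rule this out by tropicalizing. At suitable tropical points, the coordinates are the multiplicities of $\bigoplus_k\beta^kS$ for a spherical object $S$. They are therefore sums of nonnegative contributions, one for each period.

\medskip

\noindent\textbf{Layout of the article.}
Section \ref{sec:braids} collects what we need on braid groups and states Theorem \ref{thm:galleries}. In Section \ref{sec:wild}, we recall wild character varieties and translate the action of the wild mapping class group into the language of galleries. Section \ref{sec:faithful} deduces the main theorem and its consequence for quantum groups. The proof of Theorem \ref{thm:galleries} occupies Section \ref{sec:proof}, which depends only on Section \ref{sec:braids}.

\medskip

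\noindent\textbf{Comment on the group.}
Throughout, $G$ is a connected complex algebraic group with simple Lie algebra $\mathfrak g$, so its center is finite. We fix a maximal torus and a Borel subgroup $T\subset B$, and we denote by $B^-=TN^-$ the opposite Borel subgroup. The roots are $\Phi$, the simple roots are $(\alpha_i)_{i\in\Lambda}$, the Weyl group is $W$, and $\tf=\operatorname{Lie}T$. For $I\subset\Lambda$, we write $\Phi_I$ and $W_I$ for the corresponding subsystem and subgroup. The vector $v\in\tf$ is defined by $\alpha_i(v)=1$ for all $i\in\Lambda$.

\section{Braid groups and galleries} \label{sec:braids}

In this section we fix our conventions on braid groups (\S\ref{ss:braids}) and recall the braids that normalize a parabolic subgroup (\S\ref{ss:ribbons}). We then introduce periodic galleries and state our main technical result (\S\ref{ss:galleries}).

\subsection{Braid groups} \label{ss:braids}

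We follow \cite{BS,De72}. Let $\Br$ be the braid group of $W$, with generators $(\sigma_i)_{i\in\Lambda}$, positive monoid $\Br^+\subset\Br$ and projection $x\mapsto w_x\in W$. We write $x\preceq y$ if $x^{-1}y\in\Br^+$. This partial order is invariant under left multiplication, and its intervals are denoted $[x,y]$. An \emph{edge of color $i$} is a pair $(x,x\sigma_i)$. Any two maximal chains of an interval are related by braid moves.

A braid is \emph{simple} if it is the positive lift of an element of $W$. Let $\Delta_I$ be the lift of the longest element $w_I$ of $W_I$, and put $\Delta=\Delta_\Lambda$. Then $\Delta_I$ is the least common multiple of the $\sigma_i$ with $i\in I$, and it permutes them by conjugation. These elements generate a copy $\Br_I$ of the braid group of $W_I$, in which $\Delta_I^2$ is central. Every central element of $\Br_I$ is a product of powers of the $\Delta_J$, where $J$ runs over the connected components of $I$.

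The \emph{root sequence} of a positive word $\sigma_{i_1}\cdots\sigma_{i_\ell}$ consists of the roots $s_{i_1}\cdots s_{i_{k-1}}\alpha_{i_k}$, for $1\le k\le\ell$. Up to order, it depends only on the braid.

Let $\tf_{\rm reg}\subset\tf$ be the complement of the root hyperplanes. The group $\Br=\pi_1(\tf_{\rm reg}/W)$ acts on the universal cover of $\tf_{\rm reg}$. A \emph{chamber} is a connected component of the preimage of $\{\xi\mid \re\alpha(\xi)\neq0\text{ for all }\alpha\in\Phi\}$. The action on chambers is simply transitive, so we label them by $\Br$, in such a way that chamber $1$ contains a lift of $v$. We call a path $\xi(\theta)$ in $\tf_{\rm reg}$ \emph{positive} if $\arg\alpha(\xi(\theta))$ has positive derivative whenever $\re\alpha(\xi(\theta))=0$. A positive crossing of a single wall leads from a chamber $x$ to a chamber $x\sigma_i$. Translating a path by a small general real vector, we get the following property.
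\begin{enumerate}
\item[(P)] If a positive path leads from chamber $x$ to chamber $y$, then $x\preceq y$. The hyperplanes crossed by its real part are, with multiplicity, the $w_x$-translates of those in the root sequence of $x^{-1}y$. In particular, $x^{-1}y$ is simple if no hyperplane is crossed twice.
\end{enumerate}

\subsection{Ribbons} \label{ss:ribbons}

The results of this subsection are essentially known, see \cite{Pa}. We prove them in the form that we need.

\begin{defn}
Let $I\subset\Lambda$. An \emph{$I$-ribbon} is a braid $p\in\Br^+$ whose root sequence does not meet $\Phi_I$, and such that for each $j\in I$ we have $p^{-1}\sigma_jp=\sigma_{j'}$ for some $j'\in\Lambda$. We denote by $I^p$ the set of these $j'$.
\end{defn}

For an $I$-ribbon $p$ we have $w_p\alpha_{j'}=\alpha_j$, because the hyperplane of $\alpha_j$ is never crossed. Hence, for $q\in\Br^+$, the product $pq$ is an $I$-ribbon if and only if $q$ is an $I^p$-ribbon. For $I\subset J$, the simple braid $\Delta_{I,J}:=\Delta_I^{-1}\Delta_J$ is an $I$-ribbon with root sequence $\Phi_J^+\setminus\Phi_I^+$. We call it \emph{elementary} if $|J\setminus I|=1$.

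The $I$-ribbons that commute with $\Br_I$ form a monoid $\Rib_I^+$, and we let $\Rib_I\subset\Br$ be the group that they generate. Note that $\Rib_\emptyset=\Br$, that $\Rib_J^+\subset\Rib_I^+$ for $I\subset J$, and that $\Delta_I^{-2}\Delta_J^2\in\Rib_I^+$. We put
\[
\tau_I:=\Delta_I^{-2}\Delta^2 .
\]

\begin{lem} \label{lem:ribbon}
Let $p$ be an $I$-ribbon, and let $J\supset I$ be such that $\sigma_s\preceq p$ for all $s\in J\setminus I$. Then $\Delta_{I,J}\preceq p$. In particular, every ribbon is a product of elementary ribbons.
\end{lem}
\begin{proof}
The braid $\Delta_Ip=p\Delta_{I^p}$ is divisible on the left by $\sigma_s$ for every $s\in J$, hence by $\Delta_J$. If $p\ne1$, its first letter $\sigma_s$ has $s\notin I$, since $\alpha_s$ belongs to the root sequence. The last claim follows by induction on the length.
\end{proof}

For $I\subset J$, consider the hyperplane complement
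\[
X_{I,J}:=\{\xi\in\tf\mid \alpha(\xi)=0\text{ for }\alpha\in\Phi_I,\ \ \alpha(\xi)\ne0\text{ for }\alpha\in\Phi_J\setminus\Phi_I\},
\]
with a base point at which $\re\alpha>0$ for all $\alpha\in\Phi_J^+\setminus\Phi_I$. Adding $\varepsilon v$ to a loop, for a small $\varepsilon>0$, gives a loop in $X_{\emptyset,J}$. This defines a homomorphism $c_{I,J}\colon\pi_1(X_{I,J})\to\Br_J$. Its image consists of pure braids with winding number zero around the hyperplanes of $\Phi_I$.

\begin{lem} \label{lem:cabling}
The map $c_{I,J}$ is injective and takes values in $\Rib_I$. It sends the rotation $\theta\mapsto e^{\mathrm i\theta}\xi$, $0\le\theta\le2\pi$, to $\Delta_I^{-2}\Delta_J^2$.
\end{lem}
\begin{proof}
Rotating $\xi+\varepsilon v$ gives $\Delta_J^2$, while rotating only $\varepsilon v$ gives $\Delta_I^2$. This proves the last claim.

The real chambers of $X_{I,J}$ are faces of Weyl chambers of $\Phi_J$. Adding $\varepsilon v$ pushes such a face into the adjacent Weyl chamber on which $\Phi_I^+$ is positive. By (P), the positive crossings of its walls correspond bijectively to the elementary ribbons in $\Br_J$ that start there. Thus a sequence of positive wall crossings from the base chamber is the same as an $I$-ribbon in $\Br_J$ together with a factorization into elementary ribbons.

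We use two standard facts about such arrangements \cite{De72}. First, two positive paths with the same ends, each crossing no hyperplane twice, are homotopic. Second, the rotation is central, and every loop is homotopic to a positive path after multiplication by a large power of it. The second fact shows that $c_{I,J}$ takes values in $\Rib_I$. It also reduces injectivity to the claim that two factorizations of the same ribbon $p$ give homotopic paths.

We prove this claim by induction on the length of $p$. If the first factors agree, we cancel them. Otherwise they are $\Delta_{I,I\cup\{s\}}$ and $\Delta_{I,I\cup\{s'\}}$ with $s\neq s'$, and Lemma \ref{lem:ribbon} gives $p=\Delta_{I,I\cup\{s,s'\}}\,q$ for a ribbon $q$. Fix a factorization of $q$. The ribbon $\Delta_{I,I\cup\{s,s'\}}$ has a factorization starting with either of the two first factors. By induction, each of our two paths is homotopic to one of these, followed by the factorization of $q$. Since $\Delta_{I,I\cup\{s,s'\}}$ is simple, we conclude by the first fact.
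\end{proof}

\subsection{Periodic galleries} \label{ss:galleries}

A \emph{gallery} on a subset $\Omega\subset\Br$ is a map $f\colon\Omega\to G/B$ such that $f(x)$ and $f(x\sigma_i)$ are in relative position $s_i$ for each edge contained in $\Omega$. Along a reduced word, a gallery is determined by its two ends, so galleries can be transported through braid moves. Deligne proved that the result does not depend on the chosen sequence of moves.

\begin{prop}[\cite{De97}, see also \cite{BM}] \label{prop:Deligne}
A gallery on a maximal chain of $[x,y]$ extends uniquely to a gallery on $[x,y]$, and the extension depends algebraically on the data. If $x^{-1}y$ is simple, there exists $k\in G$ such that $f(z)=kw_zB$ for all $z\in[x,y]$.
\end{prop}

For $1\ne\beta\in\Br^+$, we set
\[
\Omega_\beta:=\bigcup_{N\ge0}[\beta^{-N},\beta^N],\qquad Z_\beta:=\{b\in\Omega_\beta\mid b\beta=\beta b\}.
\]
If $b$ commutes with $\beta$ and lies in $[\beta^{-N},\beta^N]$, then so does $b^{-1}$, and $b[\beta^{-M},\beta^M]$ is contained in $[\beta^{-M-N},\beta^{M+N}]$. Hence $Z_\beta$ is a group, which acts on $\Omega_\beta$ by left multiplication.

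\begin{defn}
The variety of \emph{periodic galleries} $\Xc(\beta)$ consists of the pairs $(g,f)$, where $g\in G$ and $f$ is a gallery on $\Omega_\beta$ such that $f(\beta x)=gf(x)$ for all $x$.
\end{defn}

By Proposition \ref{prop:Deligne}, a word of length $\ell$ for $\beta$ identifies $\Xc(\beta)$ with the variety of tuples $(g,f_0,\dots,f_\ell)$ in which consecutive flags have the prescribed relative positions and $f_\ell=gf_0$. Hence $\Xc(\beta)$ is smooth and irreducible. The group $G$ acts on it, and each $b\in Z_\beta$ defines a $G$-equivariant automorphism
\[
(g,f)\longmapsto(g,f^b),\qquad f^b(x):=f(bx).
\]

We say that an equivariant automorphism of an irreducible $G$-variety \emph{preserves the general orbit} if the points that it maps into their own orbit form a dense set. This set is constructible, so it then contains a dense open subset. Clearly, the powers of $\beta$ preserve all the orbits of $\Xc(\beta)$.

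\begin{thm} \label{thm:galleries}
Let $I\subsetneq\Lambda$, and let $\beta=p\,\tau_I$ with $p\in\Rib_I^+$. If $b\in Z_\beta\cap\Rib_I$ preserves the general orbit of $\Xc(\beta)$, then $b$ is a power of $\beta$.
\end{thm}

We will prove this theorem in Section \ref{sec:proof}. For $I=\emptyset$, it applies to every positive braid $\beta$ divisible by $\Delta^2$. In that case $\Omega_\beta=\Br$, and $b$ is any element of the centralizer of $\beta$.

\section{Wild character varieties and wild mapping class groups} \label{sec:wild}

In the first two subsections, we recall the objects from \cite{Bo14} that appear in our main theorem. We use their standard equivalent description by Stokes filtrations, for which we refer to \cite{Bo21,BBMY}. In \S\ref{ss:dictionary}, we relate them to periodic galleries.

\subsection{Stokes filtrations} \label{ss:Stokes}

An (untwisted) \emph{irregular type} is an expression $Q=\sum_{j=1}^rA_jz^{-j}$ with $A_j\in\tf$. For a root $\alpha$, let $d_\alpha\geq0$ be the pole order of $\alpha\circ Q$. The centralizer $H$ of $Q$ is the Levi subgroup whose roots are those with $d_\alpha=0$. The \emph{admissible deformations} of $Q$ are the irregular types with the same numbers $d_\alpha$. They form a space $\mathbf B_Q$, and
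\[
\Gamma_Q:=\pi_1(\mathbf B_Q,Q)
\]
is the \emph{local wild mapping class group}. Rotating the coordinate gives the loop $\theta\mapsto Q(e^{-\mathrm i\theta}z)$, whose class $\delta\in\Gamma_Q$ is central.

A real number $\theta$ is a \emph{Stokes direction} if $\re\big(\alpha(A_{d_\alpha})e^{\mathrm id_\alpha\theta}\big)=0$ for some root with $d_\alpha>0$. For any other $\theta$, let $P_\theta$ be the parabolic subgroup generated by $H$ and by the root groups for which this real part is positive.

\begin{defn} \label{def:Stokes}
A \emph{Stokes filtration} with monodromy $g\in G$ is a family of points $F(\theta)\in G/P_\theta$, defined away from the Stokes directions, such that:
\begin{enumerate}
\item[\textup{(i)}] $F(\theta+2\pi)=gF(\theta)$;
\item[\textup{(ii)}] for each $\theta_0\in\RR$, there is $k\in G$ with $F(\theta)=kP_\theta$ for all $\theta$ near $\theta_0$.
\end{enumerate}
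We denote by $\Yc(Q)$ the $G$-variety of the pairs $(g,F)$.
\end{defn}

The elements $k$ in (ii) are called \emph{splittings}. Modulo the unipotent radicals of the $P_\theta$, they define the \emph{graded} $H$-local system on the circle, whose monodromy $h\in H$ is the \emph{formal monodromy}. In the coordinates of \cite{Bo14}, we have
\begin{equation} \label{eq:fission}
\Yc(Q)\cong G\times^H\Big(H\times\prod_d\Sto_d\Big).
\end{equation}
The last two factors record $h$ and the Stokes factors $K_d\in\Sto_d$. Each $\Sto_d$ is a unipotent group which is a product of root groups, and every root with $d_\alpha>0$ occurs in one of them. In particular, $\Yc(Q)$ is irreducible.

Given a path $(Q_s)_{s\in[0,1]}$ in $\mathbf B_Q$, Definition \ref{def:Stokes} makes sense for families $F(\theta,s)$: the element $g$ is fixed, and we ask for a splitting near each point $(\theta_0,s_0)$. These are the isomonodromic families, so parallel transport sends $(g,F(\cdot,0))$ to $(g,F(\cdot,1))$. In this way, $\Gamma_Q$ acts on $\Yc(Q)$ by $G$-equivariant algebraic automorphisms.

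\subsection{Wild Riemann surfaces}

Let $\Sigma$ be a compact connected Riemann surface with $n\ge1$ marked points, and let $Q_1,\dots,Q_n$ be irregular types at these points, written in local coordinates. We denote these data by $\bS$, and we let $\Sigma^\circ$ be the surface with boundary obtained by real blow-up of the marked points.

A \emph{Stokes local system} is a tuple $(\rho,F_1,\dots,F_n)$. Here $\rho\colon\pi_1(\Sigma^\circ)\to G$ is a representation with boundary monodromies $g_1,\dots,g_n$, and $(g_i,F_i)\in\Yc(Q_i)$. By \cite{Bo14}, the isomorphism classes of Stokes local systems are the orbits of $\mathbf H=\prod_iH_i$ on a smooth affine variety $\Hom_{\mathbb S}$. The points of $\Hom_{\mathbb S}$ are representations of a groupoid with one base point on each boundary circle, and the \emph{wild character variety} is
\[
\Mc_B(\bS):=\Hom_{\mathbb S}/\!\!/\,\mathbf H .
\]

The \emph{wild mapping class group} $\Gamma_{\bS}$ is the fundamental group of the moduli stack of admissible deformations of $\bS$, see \cite{Bo14,DRT2}. The choice of jets of local coordinates gives a bundle over this stack, whose fiber is homotopy equivalent to $(\CC^\times)^n$. Its total space is the product of $\prod_i\mathbf B_{Q_i}$ with the moduli of curves endowed with such jets. Therefore
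\begin{equation} \label{eq:WMCG}
\Gamma_{\bS}=\Big(\Mod(\Sigma^\circ)\times\prod_{i=1}^n\Gamma_{Q_i}\Big)\Big/\big\langle D_1\delta_1,\dots,D_n\delta_n\big\rangle,
\end{equation}
and the reader may take this as a definition. Here $\Mod(\Sigma^\circ)$ is the mapping class group that fixes the boundary pointwise, and $D_i$ is the suitably oriented Dehn twist about the $i$-th boundary circle. The group $\Mod(\Sigma^\circ)$ acts on Stokes local systems by pullback. The group $\Gamma_{Q_i}$ acts on $F_i$ as in \S\ref{ss:Stokes} and does not change the other data.

\subsection{From Stokes filtrations to galleries} \label{ss:dictionary}

Fix $Q\ne0$. After rotating the coordinate, we assume that $0$ is not a Stokes direction, and we choose $B\subset P_0$. Then $\{\alpha\mid d_\alpha<j\}=\Phi_{I_j}$ for a chain
\[
I:=I_1\subset I_2\subset\dots\subset I_{r+1}=\Lambda,\qquad I\neq\Lambda,
\]
and the coefficients $A_j$ identify $\mathbf B_Q$ with $\prod_{j=1}^rX_{I_j,I_{j+1}}$, as in \cite{DRT1}.

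Let $\gamma=(Q_s)$ be a loop in $\mathbf B_Q$ based at $Q$. For large $R>0$, the vector
\[
\xi(\theta,s,R):=Q_s(R^{-1}e^{-\mathrm i\theta})+v
\]
belongs to $\tf_{\rm reg}$ for all $(\theta,s)$, and $\theta\mapsto\xi(\theta,s,R)$ is a positive path. We lift $\xi$ to the universal cover so that $\xi(0,0,R)$ lies in chamber $1$. If $\theta$ is not a Stokes direction of $Q_s$, the lift stays in a fixed chamber $x(\theta,s)\in\Br$ as $R\to\infty$, and this chamber is locally constant in $(\theta,s)$. We obtain a homomorphism $c\colon\Gamma_Q\to\Br$ with values in pure braids, such that
\begin{equation} \label{eq:deck}
x(\theta,1)=c(\gamma)\,x(\theta,0),\qquad x(\theta+2\pi,s)=\beta\,x(\theta,s),\quad\text{where }\beta:=c(\delta).
\end{equation}

\begin{lem} \label{lem:c}
The map $c$ is injective and takes values in $Z_\beta\cap\Rib_I$. Moreover, $\beta\in\Rib_I^+\tau_I$, and all the chambers $x(\theta,s)$ belong to $\Omega_\beta$.
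\end{lem}
\begin{proof}
Let $A_j$ move along a loop while the other coefficients are fixed. The roots of $\Phi_{I_j}$ are then constant on $\xi(0,s,R)$, and the real parts of the roots outside $\Phi_{I_{j+1}}$ keep their sign. Hence $c$ restricts to $c_{I_j,I_{j+1}}$ on the $j$-th factor of $\Gamma_Q$. By Lemma \ref{lem:cabling}, it takes values in $\Rib_I$, and
\[
\beta=\prod_{j=1}^r\big(\Delta_{I_j}^{-2}\Delta_{I_{j+1}}^2\big)^{j}
=\Big(\prod_{j=1}^r\big(\Delta_{I_j}^{-2}\Delta_{I_{j+1}}^2\big)^{j-1}\Big)\tau_I\ \in\ \Rib_I^+\tau_I .
\]

Suppose that $b_1\cdots b_r=1$, with $b_j$ in the image of the $j$-th factor. Then $b_r$ belongs to $\Br_{I_r}$ and commutes with it. A central pure braid of $\Br_{I_r}$ whose winding numbers vanish is trivial, so $b_r=1$. By descending induction all the $b_j$ are trivial, and injectivity follows from Lemma \ref{lem:cabling}.

By (P), $x(\theta,s)$ increases with $\theta$. So the set $\bigcup_N[\beta^{-N}x(\theta,s),\beta^Nx(\theta,s)]$ does not depend on $\theta$. It is thus locally constant in $s$, and equal to $\Omega_\beta$. In particular $c(\gamma)=x(0,1)\in\Omega_\beta$, and $c(\gamma)$ commutes with $\beta$ because $\delta$ is central.
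\end{proof}

\begin{prop} \label{prop:lift}
If $\gamma\in\Gamma_Q$ preserves the general orbit of $\Yc(Q)$, then $c(\gamma)$ preserves the general orbit of $\Xc(\beta)$.
\end{prop}
\begin{proof}
For $x=x(\theta,s)$, put $B_\theta:=w_xBw_x^{-1}$. We have $B_\theta\subset P_\theta$ and $B_\theta\cap H=B\cap H$. Define \emph{refined} Stokes filtrations by replacing $P_\theta$ with $B_\theta$ in Definition \ref{def:Stokes}. For $(g,f)\in\Xc(\beta)$, we set
\[
\widetilde F(\theta,s):=f(x)\,w_x^{-1}\in G/B_\theta,\qquad x=x(\theta,s).
\]
This family satisfies (i), by \eqref{eq:deck} and since $\beta$ is pure. To check (ii) near $(\theta_0,s_0)$, put $x_\pm=x(\theta_0\pm\eta,s_0)$ for a small $\eta>0$. By (P), the braid $x_-^{-1}x_+$ is simple, and $x(\theta,s)\in[x_-,x_+]$ for $(\theta,s)$ near $(\theta_0,s_0)$. Proposition \ref{prop:Deligne} gives $k\in G$ with $f(x)=kw_xB$ on this interval, and $k$ is a splitting.

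Conversely, the splittings of a refined filtration for $Q$ define a gallery along a maximal chain of $[1,\beta]$, by the same formula. Thus $f\mapsto\widetilde F(\cdot,0)$ identifies $\Xc(\beta)$ with the space of refined filtrations. By \eqref{eq:deck}, the filtration $\widetilde F(\cdot,1)$ corresponds to $f^{c(\gamma)}$. Hence the forgetful map $\Xc(\beta)\to\Yc(Q)$ intertwines $c(\gamma)$ with $\gamma$.

The refinements of a Stokes filtration are the flat reductions of its graded local system to $B\cap H$, that is, the fixed points of $h$ on $H/(B\cap H)$. So the forgetful map is surjective. Let $\mu(g,f)\in T$ be the monodromy of the $T$-local system induced by this reduction. The map $\mu$ is $G$-invariant. It is constant along the family $\widetilde F(\cdot,s)$, hence invariant under $c(\gamma)$. It is also surjective, because we can keep $f|_{[1,\beta]}$ and multiply $g$ by any element of the stabilizer of $f(1)$. So, at a general point, $\mu$ is regular and has trivial stabilizer in $W_I$. The $|W_I|$ refinements of the underlying filtration then have distinct values of $\mu$.

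Now let $(g,f)$ be general. By assumption, there is $k\in G$ such that $(g,f^{c(\gamma)})$ and $k\cdot(g,f)$ refine the same Stokes filtration. They have the same value of $\mu$, so they are equal.
\end{proof}

\section{Faithfulness: the local and the global case} \label{sec:faithful}

\subsection{The local wild mapping class group}

Combining Lemma \ref{lem:c} and Proposition \ref{prop:lift} with Theorem \ref{thm:galleries}, we obtain the local form of our result.

\begin{prop} \label{prop:local}
Let $Q\neq0$ be an irregular type. If $\gamma\in\Gamma_Q$ preserves the general orbit of $\Yc(Q)$, then $\gamma$ is a power of $\delta$.
\end{prop}

To globalize it, we need enough stable points. For $Q\ne0$, we call a point of $\Yc(Q)$ \emph{good} if the tuple $(h,(K_d))$ from \eqref{eq:fission} lies in no proper parabolic subgroup of $G$, and its centralizer is the center of $G$. For $Q=0$, we have $\Yc(Q)=G$ and we call every point good.

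\begin{lem} \label{lem:good}
The good points form a dense open subset of $\Yc(Q)$, whose image under $(g,F)\mapsto g$ contains a dense open subset of $G$.
\end{lem}
\begin{proof}
We may assume that $Q\ne0$. The tuples that lie in no proper parabolic subgroup are the stable points for conjugation \cite{Ri}. They form an open set on which the action is proper, so goodness is an open condition.

Take $h$ generating a dense subgroup of $T$, and take each $K_d$ with all its root coordinates nonzero. The closed subgroup generated by these elements meets $\Sto_d$ in a $T$-stable subgroup containing $K_d$, so it contains $\Sto_d$. It thus contains all the root groups outside $H$. These generate a normal subgroup of $G$, hence $G$ itself. So good points exist.

Finally, fix a gallery along a word for $\beta$, with $f_0=B$ and all its flags in $N^-B/B$. Writing $f_\ell=uB$ with $u\in N^-$, we may take for $g$ any element of $uT$. Hence the image of $\Yc(Q)$ in $G$ contains every regular semisimple element. We conclude because $\Yc(Q)$ is irreducible.
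\end{proof}

\subsection{The main theorem}

\begin{thm} \label{thm:main}
Let $\bS$ be a wild Riemann surface with at least one nonzero irregular type, and assume that $\bS$ is not a sphere with a single marked point. Then $\Gamma_{\bS}$ acts faithfully on $\Mc_B(\bS)$.
\end{thm}

\begin{proof}
Call a Stokes local system \emph{good} if each $(g_i,F_i)$ is good. Since $\Sigma^\circ$ is not a disc, each boundary loop is nontrivial in the free group $\pi_1(\Sigma^\circ)$. So each map $g_i\colon\Hom(\pi_1(\Sigma^\circ),G)\to G$ is dominant \cite{Bor}. By Lemma \ref{lem:good}, every $\rho$ in a dense open subset of $\Hom(\pi_1(\Sigma^\circ),G)$ underlies a good Stokes local system. It follows also that, for each $i$, the restrictions $(g_i,F_i)$ of good Stokes local systems are dense in $\Yc(Q_i)$.

A good Stokes local system is a stable point of $\Hom_{\mathbb S}$. Indeed, let $(\lambda_1,\dots,\lambda_n)$ be a cocharacter of $\mathbf H$ along which it has a limit, and choose $i$ with $Q_i\ne0$. The formal monodromy and the Stokes factors at the $i$-th point lie in the parabolic subgroup defined by $\lambda_i$, so $\lambda_i$ is trivial. The element $C\in G$ attached to a path between the $i$-th and the $j$-th base points is moved to $\lambda_jC\lambda_i^{-1}$, so every $\lambda_j$ is trivial. Stability follows from the Hilbert--Mumford criterion. Consequently, an element of $\Gamma_{\bS}$ that acts trivially on $\Mc_B(\bS)$ preserves the isomorphism class of each good Stokes local system.

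Let $(\varphi,\gamma_1,\dots,\gamma_n)$ represent such an element in \eqref{eq:WMCG}. Neither $\varphi$ nor the $\gamma_j$ with $j\ne i$ change the isomorphism class of $(g_i,F_i)$. Hence $\gamma_i$ preserves the general orbit of $\Yc(Q_i)$. If $Q_i\neq0$, it is a power of $\delta_i$ by Proposition \ref{prop:local}, and if $Q_i=0$ the group $\Gamma_{Q_i}$ is trivial. Using the relations in \eqref{eq:WMCG}, we may therefore assume that all the $\gamma_i$ are trivial. It remains to show that $\varphi$ is trivial in $\Gamma_{\bS}$. Note that $D_i$ is trivial in $\Gamma_{\bS}$ when $Q_i=0$.

We first treat the case $\varphi=\prod_iD_i^{k_i}$. This element does not change $\rho$, and it replaces $F_i$ by $g_i^{\pm k_i}F_i$. So, for each good Stokes local system, there is $k\in G$ centralizing $\rho$ such that $kF_i=g_i^{\pm k_i}F_i$ for all $i$. By goodness,
\begin{equation} \label{eq:central}
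k^{-1}g_i^{\pm k_i}\ \text{ is central in $G$ whenever }Q_i\neq0 .
\end{equation}
If $\chi(\Sigma^\circ)<0$, then $k$ is central for a general $\rho$. As $g_i$ is dominant, \eqref{eq:central} gives $k_i=0$ whenever $Q_i\ne0$, and $\varphi$ is trivial in $\Gamma_{\bS}$. If $\Sigma^\circ$ is an annulus, then $\Mod(\Sigma^\circ)$ is generated by either of the two boundary twists. There is nothing to prove if one of the irregular types vanishes. Otherwise we can take $k_2=0$. Then $k$ is central by \eqref{eq:central}, and we get $k_1=0$ as before.

Finally, let $\chi(\Sigma^\circ)<0$ and let $\varphi$ be arbitrary. It preserves the conjugacy class of a general $\rho$, so it fixes every invariant function on $\Hom(\pi_1(\Sigma^\circ),G)$. Take a complete hyperbolic structure of finite area on the punctured surface, lift its holonomy to $\operatorname{SL}_2(\RR)$, and compose with a principal homomorphism $\operatorname{SL}_2\to G$. The trace in the adjoint representation is then a strictly increasing function of the length of a closed geodesic. Hence $\varphi$ acts trivially on Teichm\"uller space. A mapping class of a punctured hyperbolic surface that fixes each puncture and acts trivially on Teichm\"uller space is trivial, except for the elliptic involution of the once-punctured torus \cite{FM}. So $\varphi$ is a product of boundary twists, and we are done, unless we are in this exceptional case. There, $\varphi^2$ is an odd power of $D_1$ and $Q_1\ne0$, which contradicts the previous paragraph.
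\end{proof}

\begin{rem} \label{rem:sphere}
The assumption on $\bS$ cannot be dropped. Take the sphere with one marked point and $Q=A/z$, where $A$ is regular. The relation $hK_2K_1=1$ forces $h=K_1=K_2=1$, so $\Mc_B(\bS)$ is a point. However, $\Gamma_{\bS}$ is the quotient of the pure braid group by $\langle\Delta^2\rangle$, which is infinite if the rank of $G$ is at least two.
\end{rem}

\subsection{Application: the quantum Weyl group}

Let $U_q(\mathfrak g)$ be the quantized enveloping algebra over $\CC(q)$, and let $b\mapsto T_b$ be Lusztig's action of $\Br$ on it \cite{Lu93}.

\begin{cor} \label{cor:Lusztig}
The homomorphism $\Br\to\operatorname{Aut}\big(U_q(\mathfrak g)\big)$, $b\mapsto T_b$, is injective.
\end{cor}
\begin{proof}
Assume that $T_b$ is the identity. Its action on the Cartan part shows that $b$ is pure. Take $G$ simply connected and $Q=A/z$ with $A$ regular, so that $\Gamma_Q$ is the pure braid group and $\delta=\Delta^2$. By \cite{DKP}, Lusztig's action specializes at $q=1$ to an action on the dual group $G^*$, which is a finite covering of the space of Stokes data $(h,K_1,K_2)$ in \eqref{eq:fission}. By \cite{Bo02}, this is the action by isomonodromy. Hence $b$ preserves all the orbits of $\Yc(Q)$, and Proposition \ref{prop:local} gives $b=\Delta^{2k}$. In terms of the standard generators, $T_{\Delta^2}$ fixes $\mathsf K_i$ and sends $\mathsf E_i$ to a nonzero multiple of $\mathsf K_i^{\pm2}\mathsf E_i$, where the sign depends on the convention. Therefore $k=0$.
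\end{proof}

\section{Proof of Theorem \ref{thm:galleries}} \label{sec:proof}

Throughout this section, $I$, $\beta$ and $b$ are as in Theorem \ref{thm:galleries}. In \S\ref{ss:trop}, we extract from the hypothesis on $b$ a statement about certain integer-valued functions. We interpret these functions in a triangulated category in \S\S\ref{ss:twists}--\ref{ss:rigid}, and we conclude in \S\ref{ss:end}.

\subsection{Unfolding} \label{ss:unfold}

Up to isogeny, $G$ is the fixed subgroup of a pinned automorphism of a simply-laced simple group $\widehat G$. We choose this automorphism so that each of its orbits on the Dynkin diagram $\widehat\Lambda$ consists of pairwise non-adjacent vertices; it is trivial if $G$ is simply-laced. Each $i\in\Lambda$ is identified with such an orbit, and $\widehat I$ denotes the union of the orbits in $I$. The flag variety of $G$ embeds in that of $\widehat G$, and the negative simple root groups satisfy $y_i(t)=\prod_{a\in i}y_a(t)$. The assignment $\sigma_i\mapsto\prod_{a\in i}\sigma_a$ embeds $\Br$ in $\widehat\Br$ and sends $\Delta_J$ to $\Delta_{\widehat J}$, see \cite{Cr}.

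Fix an order on each orbit. Then each edge of $\Br$ unfolds into a chain of edges of $\widehat\Br$. A gallery on $\Omega_\beta$ extends uniquely to a $\widehat G$-gallery on the set $\widehat\Omega_\beta\subset\widehat\Br$, defined in the same way. Indeed, we can unfold it along one chain and apply Proposition \ref{prop:Deligne}. The result agrees with the given gallery on $\Omega_\beta$, because a braid move in $\Br$ replaces a reduced word by another, and galleries along reduced words are determined by their ends.

\subsection{Tropicalization} \label{ss:trop}

Fix $i\in\Lambda\setminus I$. Since $\sigma_i\preceq\Delta_{I,\Lambda}\preceq\tau_I\preceq\beta$, we can write $\beta=\sigma_{i_1}\cdots\sigma_{i_\ell}$ with $i_1=i$. Let $\Cc_0$ be the set of edges of the unfolded chain from $1$ to $\beta$ given by this word, and put $\Cc=\bigcup_{k\in\Z}\beta^k\Cc_0$. We call an edge of $\Cc$ \emph{marked} if it lies in the unfolding of some $(\beta^k,\beta^k\sigma_i)$. Thus $\Cc_0$ contains $|i|$ marked edges.

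\begin{defn}
An integer-valued function on the edges of $\widehat\Omega_\beta$ is \emph{tropical} if it transforms as follows under braid moves. A move $\sigma_a\sigma_c\to\sigma_c\sigma_a$ exchanges its two values, and a move $\sigma_a\sigma_c\sigma_a\to\sigma_c\sigma_a\sigma_c$ changes its three values by
\begin{equation} \label{eq:trop}
(n_1,n_2,n_3)\longmapsto(n_2+n_3-m,\ m,\ n_1+n_2-m),\qquad m=\min(n_1,n_3).
\end{equation}
\end{defn}

On an interval, a tropical function is determined by its values on one maximal chain. If these values are nonnegative, then so are all the others.

\begin{lem} \label{lem:nu}
There is a tropical function $\nu$ which is equal to $1$ on the marked edges and to $0$ on the other edges of $\Cc$. It satisfies $\nu(b^{-1}e)=\nu(e)$ for all $e\in\Cc$.
\end{lem}
\begin{proof}
For $h\in T$ and $t\in(\CC^\times)^\ell$, define a point $(g,f)\in\Xc(\beta)$ by
\[
u_k=y_{i_1}(t_1)\cdots y_{i_k}(t_k),\qquad f_k=u_kB,\qquad g=u_\ell h .
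\]
The $G$-orbits of these points are dense in $\Xc(\beta)$. Indeed, they contain every point for which $g$ is regular semisimple and fixes a flag opposite to $f_0,\dots,f_\ell$. This is a nonempty open condition, since the fixed flags form an \'etale covering of the regular semisimple locus.

Along $\Cc$, the gallery has the form $f(x)=u(x)B$ with $u(x)$ in the negative unipotent subgroup, and
\begin{equation} \label{eq:t}
u(x\sigma_a)=u(x)\,y_a\big(t(e)\big)\qquad\text{for each edge }e=(x,x\sigma_a).
\end{equation}
Here each $t(e)$ is a monomial in the $t_k$ and the $\alpha_j(h)^{\pm1}$. For adjacent vertices $a,c$, we have Lusztig's identity \cite{Lu94}
\begin{equation} \label{eq:Lusztig}
y_a(z_1)y_c(z_2)y_a(z_3)=y_c\Big(\frac{z_2z_3}{z_1+z_3}\Big)\,y_a(z_1+z_3)\,y_c\Big(\frac{z_1z_2}{z_1+z_3}\Big).
\end{equation}
By uniqueness in Proposition \ref{prop:Deligne}, it follows that \eqref{eq:t} holds on any given interval of $\widehat\Omega_\beta$ for general $(h,t)$. Moreover, each $t(e)$ is a subtraction-free rational function of the $t_k$ and the $\alpha_j(h)$. We may therefore substitute $h=1$, $t_1=\varepsilon$ and $t_2=\dots=t_\ell=1$. Let $\nu(e)$ be the order of the resulting function at $\varepsilon=0$. Leading coefficients are positive, so no cancellation occurs in \eqref{eq:Lusztig}, and $\nu$ is tropical. It has the required values on $\Cc$, hence $\nu\geq0$.

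If $e$ is an edge of $\Omega_\beta$, then $t$ takes the same value on all the edges of its unfolding, because $f$ is a gallery for $G$. We write $t(e)$ and $\nu(e)$ for the common values.

For general $(h,t)$, the centralizer of $g$ is a maximal torus of $B^-$, and by hypothesis it contains an element $k$ with $f^b=kf$. Write $k\in N^-h'$ with $h'\in T$. Then $u(bx)=k\,u(x)\,h'^{-1}$, so that $t(be)=\alpha_j(h')^{-1}t(e)$ for the edges $e$ of $\Omega_\beta$ of color $j$. Hence
\[
t(be)/t(e)=t(be')/t(e')
\]
as rational functions, for any two edges $e,e'$ of the same color. Taking orders, we find integers $c_j$ such that $\nu(be)=\nu(e)+c_j$ for all edges $e$ of $\Omega_\beta$ of color $j$. Now $b$ permutes these edges, and $\nu\ge0$. Applying arbitrary positive and negative powers of $b$, we get $c_j=0$.
\end{proof}

\subsection{Spherical twists} \label{ss:twists}

Let $\Dc$ be the triangulated category attached to the Kleinian singularity of type $\widehat\Lambda$ in \cite{Bri}. We use the following properties, see \cite{Bri,ST}.
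\begin{enumerate}
\item[(D1)] $\Dc$ is $2$-Calabi--Yau, that is, $\Hom(M,N[2])\cong\Hom(N,M)^*$.
\item[(D2)] $\Dc$ has a bounded t-structure whose heart $\Ac$ is the category of finite-dimensional modules over the preprojective algebra of $\widehat\Lambda$. The simple objects $S_a$ of $\Ac$ are spherical, and $[S_a]\mapsto\alpha_a$ identifies $K_0(\Dc)$ with the root lattice. The Euler form is the Cartan pairing.
\item[(D3)] $\widehat\Br$ acts on $\Dc$, with $\sigma_a$ acting as the inverse spherical twist along $S_a$. It induces the reflection $s_a$ on $K_0(\Dc)$. For $x\in\widehat\Br$, the braid $x\sigma_ax^{-1}$ acts as the inverse twist along $xS_a$.
\item[(D4)] The heart $\sigma_a\Ac$ is the tilt of $\Ac$ at $S_a$. Writing $\Uc:=\Dc^{\le0}$, this means that $\sigma_a\Uc=\{M\in\Uc\mid\Hom(M,S_a)=0\}$.
\end{enumerate}
For $J\subset\widehat\Lambda$, we denote by $\Ac_J\subset\Ac$ the Serre subcategory generated by the $S_a$ with $a\in J$. By (D4), $x\preceq y$ implies $y\Uc\subset x\Uc$, and we set
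\[
\Dc_{[x,y]}:=\{M\in x\Uc\mid \Hom(N,M)=0\text{ for all }N\in y\Uc\}.
\]

\begin{lem} \label{lem:simple}
\hfill
\begin{enumerate}
\item[\textup{(i)}] If $x\in\widehat\Br$ is simple, then $\Uc[1]\subset x\Uc\subset\Uc$. The object $xS_a$ lies in $\Ac$ if $w_x\alpha_a>0$, and in $\Ac[1]$ otherwise.
\item[\textup{(ii)}] For $J\subset\widehat\Lambda$, we have $\Dc_{[1,\Delta_J]}\subset\Ac_J$.
\item[\textup{(iii)}] Every element of $\Rib_I$ permutes the objects $S_a$ with $a\in\widehat I$.
\end{enumerate}
\end{lem}
\begin{proof}
(i) We argue by induction on the length. If $\Uc[1]\subset x\Uc\subset\Uc$, then $x\Ac$ is a tilt of $\Ac$. So each of its simple objects lies in $\Ac$ or in $\Ac[1]$, according to the sign of its class. If $x\sigma_a$ is simple, then $w_x\alpha_a>0$, so $xS_a\in\Ac$ and $\Hom(\Uc[1],xS_a)=0$. By (D4), we get $\Uc[1]\subset x\sigma_a\Uc$.

(ii) By (i), an object $M\in\Dc_{[1,\Delta_J]}$ lies in $\Ac\cap\Delta_J\Ac[-1]$. Hence $[M]\ge0$ and $w_J[M]\le0$. As $w_J$ does not change the coefficients of the simple roots outside $J$, these coefficients vanish.

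(iii) An elementary $J$-ribbon $p$ is a simple braid of $\widehat\Br$, and $w_p$ maps the simple roots of $\widehat{J^p}$ to those of $\widehat J$. By (i), $p$ maps the corresponding simple objects to simple objects. We conclude by Lemma \ref{lem:ribbon}.
\end{proof}

In particular, $\Delta S_a\cong S_{a^*}[1]$, where $\alpha_{a^*}=-w_\Delta\alpha_a$. Therefore $\Delta^2S_a\cong S_a[2]$.

\begin{thm}[\cite{BT}] \label{thm:BT}
The action of $\widehat\Br$ on $\Dc$ is faithful: only the trivial braid acts by a functor isomorphic to the identity.
\end{thm}

\begin{cor} \label{cor:BT}
If $x\in\widehat\Br$ permutes the objects $S_a$, $a\in\widehat\Lambda$, then $x=1$.
\end{cor}
\begin{proof}
The element $w_x$ permutes the simple roots, so $w_x=1$ and $xS_a\cong S_a$ for all $a$. By (D3) and Theorem \ref{thm:BT}, the braid $x$ is central, so $x=\Delta^k$. Then $x\Ac=\Ac[k]$, which forces $k=0$.
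\end{proof}

\subsection{Multiplicities} \label{ss:mult}

For $x\preceq y$, truncating with respect to the two nested t-structures gives an additive functor $M\mapsto M_{[x,y]}\in\Dc_{[x,y]}$. These functors are compatible with passing to subintervals. An object of $\Dc_{[x,y]}$ is an iterated extension of its pieces along any chain from $x$ to $y$, and its pieces on the intervals below $x$ or above $y$ vanish.

Let $e=(x,x\sigma_a)$ be an edge, and put $S_e:=xS_a$. By (D4) and Lemma \ref{lem:simple}(ii), the category $\Dc_{[x,x\sigma_a]}$ consists of the direct sums of copies of $S_e$. We define the \emph{multiplicity} $m_M(e)$ by
\[
M_{[x,x\sigma_a]}\cong S_e^{\oplus m_M(e)} .
\]
It is additive under direct sums, and $m_{yM}(ye)=m_M(e)$ for all $y\in\widehat\Br$.

We call $M$ \emph{rigid} if $\Hom(M,M[1])=0$. The next statement is a form of Mukai's lemma, compare \cite{HMS}.

\begin{lem} \label{lem:Mukai}
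If $M$ is rigid, then so is $M_{[x,y]}$.
\end{lem}
\begin{proof}
It suffices to consider a triangle $M'\xrightarrow{\iota}M\xrightarrow{\pi}M''\xrightarrow{\partial}M'[1]$ with $\Hom(M',M'')=0$, and to show that $M'$ and $M''$ are rigid. By (D1), we have $\Hom(M'',M'[2])=0$.

Let $\phi\colon M'\to M'[1]$. Since $\phi\circ\partial[-1]=0$, the map $\iota[1]\circ\phi$ extends to a map $M\to M[1]$, so it vanishes. Hence $\phi$ factors through a map $M'\to M''$, and $\phi=0$. Similarly, let $\psi\colon M''\to M''[1]$. Since $\partial[1]\circ\psi=0$, the map $\psi\circ\pi$ lifts to a map $M\to M[1]$, so it vanishes. Hence $\psi$ factors through a map $M'[1]\to M''[1]$, and $\psi=0$.
\end{proof}

\begin{lem} \label{lem:rigid-trop}
If $M$ is rigid, then $m_M$ is tropical.
\end{lem}
\begin{proof}
By equivariance, it suffices to consider a braid move in $[1,\Delta_J]$, where $J=\{a,c\}$. We may replace $M$ by $M_{[1,\Delta_J]}$, which is a rigid object of $\Ac_J$ by Lemmas \ref{lem:simple}(ii) and \ref{lem:Mukai}. If $a$ and $c$ are not adjacent, then $M$ is a sum of copies of $S_a$ and $S_c$, and the claim is clear.

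Assume that they are adjacent. The preprojective algebra of type $A_2$ has four indecomposable modules: $S_a$, $S_c$, the module $P=\sigma_aS_c$ with socle $S_a$ and top $S_c$, and the module $P'=\sigma_cS_a$ with socle $S_c$ and top $S_a$. The objects $S_e$ along the word $\sigma_a\sigma_c\sigma_a$ are $(S_a,P,S_c)$, and those along $\sigma_c\sigma_a\sigma_c$ are $(S_c,P',S_a)$. In both cases, the first edge gives a quotient and the last one gives a subobject. So the multiplicities are:
\[
\begin{array}{c|cccc}
 & S_a & S_c & P & P'\\ \hline
\sigma_a\sigma_c\sigma_a & (1,0,0) & (0,0,1) & (0,1,0) & (1,0,1)\\
\sigma_c\sigma_a\sigma_c & (0,0,1) & (1,0,0) & (1,0,1) & (0,1,0)
\end{array}
\]
For $M=S_a^{\oplus p}\oplus S_c^{\oplus q}\oplus P^{\oplus r}\oplus P'^{\oplus s}$, the two triples are $(p+s,\,r,\,q+s)$ and $(q+r,\,s,\,p+r)$. Since $\Ext^1(S_a,S_c)\ne0$, rigidity gives $pq=0$. Then $\min(p+s,q+s)=s$, and \eqref{eq:trop} holds.
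\end{proof}

\subsection{A rigid periodic object} \label{ss:rigid}

This is the step where we use that $\beta$ contains the whole of $\tau_I$. Let $\Vc$ be the class of objects $M\in\Uc[1]$ such that $H^{-1}(M)\in\Ac_{\widehat I}$, where cohomology is taken with respect to $\Ac$. For $M\in\Vc$ and $N\in\Ac$, we have $\Hom(M,N[1])=\Hom(H^{-1}(M),N)$. Therefore
\begin{equation} \label{eq:vanish}
\Hom(M,N[1])=0\qquad\text{if }M\in\Vc,\ N\in\Ac,\text{ and }\Hom(S_a,N)=0\text{ for all }a\in\widehat I .
\end{equation}

\begin{lem} \label{lem:V}
For $a\notin\widehat I$ and $k\ge1$, we have $\beta^kS_a\in\Vc$.
\end{lem}
\begin{proof}
An element of $\Rib_I^+$ maps $\Uc[2]$ into itself, and it preserves $\Ac_{\widehat I}[1]$ by Lemma \ref{lem:simple}(iii). So it preserves $\Vc$. As $\beta^k\in\Rib_I^+\tau_I$, it suffices to show that $\tau_IS_a\cong\Delta_I^{-2}S_a[2]$ lies in $\Vc$.

The braid $\Delta_I^{-1}\Delta$ is simple, and it sends $S_{a^*}$ to $\Delta_I^{-1}S_a[1]$. The class $-w_I\alpha_a$ of this object is negative because $a\notin\widehat I$. So $\Delta_I^{-1}S_a\in\Ac$ by Lemma \ref{lem:simple}(i). The same lemma gives $\Delta_I^{-1}\Uc\subset\Uc[-1]$, hence $\Delta_I^{-2}S_a[2]\in\Uc[1]$. Finally, the twists along the $S_c$ with $c\in\widehat I$ do not change the cohomology objects modulo $\Ac_{\widehat I}$. Since $H^{-1}(S_a[2])=0$, we get $H^{-1}(\Delta_I^{-2}S_a[2])\in\Ac_{\widehat I}$.
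\end{proof}

\begin{prop} \label{prop:sum}
Let $S=\bigoplus_{a\in i}S_a$. For every edge $e$ of $\widehat\Omega_\beta$, we have
\[
\nu(e)=\sum_{k\in\Z}m_{\beta^kS}(e).
\]
\end{prop}
\begin{proof}
Choose $N$ such that $e$ lies in $[\beta^{-N},\beta^N]$. Since $\beta^kS\in\Dc_{[\beta^k,\beta^{k+1}]}$, the right-hand side equals $m_M(e)$ for $M=\bigoplus_{-N\le k<N}\beta^kS$.

The object $M$ is rigid. Indeed, $\Hom(\beta^kS,S[1])$ vanishes for $k=0$ because the vertices of $i$ are not adjacent. It vanishes for $k\ge1$ by Lemma \ref{lem:V} and \eqref{eq:vanish}, and then for $k\le-1$ by (D1). So $m_M$ is tropical, by Lemma \ref{lem:rigid-trop}.

The summands $\beta^kS_a$ of $M$ are exactly the objects $S_{e'}$ attached to the marked edges $e'$ between $\beta^{-N}$ and $\beta^N$. Hence $m_M$ and $\nu$ agree on this part of $\Cc$, and so they agree on the whole interval.
\end{proof}

\subsection{End of the proof} \label{ss:end}

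By Lemma \ref{lem:nu} and Proposition \ref{prop:sum}, and since $b$ commutes with $\beta$, we have for all $e\in\Cc$
\[
\nu(e)=\nu(b^{-1}e)=\sum_{k\in\Z}m_{\beta^kbS}(e)=\sum_{k\in\Z}m_{bS}(\beta^{-k}e).
\]
It follows that $m_{bS}$ vanishes on the unmarked edges of $\Cc$. Summing over $e\in\Cc_0$, we also get
\[
\sum_{e\in\Cc}m_{bS}(e)=|i| .
\]
Now $bS\in\Dc_{[b,b\sigma_i]}\subset\Dc_{[\beta^{-N},\beta^N]}$ for large $N$. So each of the $|i|$ summands $bS_a$ is an iterated extension of its pieces along $\Cc$, and its total multiplicity is at least one. This total is then exactly one, and $bS_a\cong S_e$ for a marked edge $e$. As $i\in\Lambda\setminus I$ was arbitrary, we have proved that for every $a\notin\widehat I$,
\begin{equation} \label{eq:ka}
bS_a\cong\beta^{k_a}S_{a'}\qquad\text{for some }k_a\in\Z\text{ and }a'\notin\widehat I .
\end{equation}

Next, we show that the integers $k_a$ are all equal. Suppose not. Since $\widehat\Lambda$ is a tree, there are $a,c\notin\widehat I$ with $k_c>k_a$ which are joined by a path $a,j_1,\dots,j_s,c$, where $s\ge0$ and all the $j_t$ lie in $\widehat I$. Starting from $N_0=S_a$, form non-split extensions
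\[
0\longrightarrow N_{t-1}\longrightarrow N_t\longrightarrow S_{j_t}\longrightarrow0,\qquad 1\le t\le s .
\]
They exist because the Euler form of $(S_{j_t},N_{t-1})$ is $-1$. Put $N=N_s$. By induction on $t$, we have $\Hom(S_j,N)=0$ for all $j\in\widehat I$. The Euler form of $(S_c,N)$ is also $-1$, so $\Hom(S_c,N[1])\ne0$.

Let $b'=\beta^{-k_a}b$. It sends $S_a$ to $S_{a'}$, and it permutes the $S_j$ with $j\in\widehat I$ by Lemma \ref{lem:simple}(iii). Hence $b'N\in\Ac$, and $\Hom(S_j,b'N)=0$ for all $j\in\widehat I$. On the other hand, $b'S_c\cong\beta^{k_c-k_a}S_{c'}$ lies in $\Vc$ by Lemma \ref{lem:V}. So \eqref{eq:vanish} gives $\Hom(b'S_c,b'N[1])=0$. This is a contradiction, because $b'$ acts by an equivalence.

Let $k$ be the common value of the $k_a$. By \eqref{eq:ka} and Lemma \ref{lem:simple}(iii), the braid $\beta^{-k}b$ permutes all the objects $S_a$. By Corollary \ref{cor:BT}, we have $b=\beta^k$ in $\widehat\Br$, hence in $\Br$. This proves Theorem \ref{thm:galleries}. \qed

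\end{document}
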